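# Closed symplectic manifolds below the middle dimension, and all failures of the Lefschetz property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a connected finite complex and let $a\in H^2(X;\mathbb Q)$ satisfy $a^n\ne0$. We construct a closed symplectic $2n$-manifold with an $n$-connected map to $X$ that pulls $a$ back to the symplectic class. We deduce a complete description of the ways in which the hard Lefschetz property can fail, and of the possible defects of symplectic harmonic cohomology, in every dimension. We also characterize the fundamental groups of closed symplectically aspherical manifolds.

## 1. Introduction

A closed symplectic manifold $(M^{2n},\omega)$ is *$s$-Lefschetz* if
$$[\omega]^{n-k}:H^k(M;\mathbb R)\to H^{2n-k}(M;\mathbb R)$$
is an isomorphism for all $k\le s$. Let $\kappa_k(M)$ be the dimension of the kernel of this map. Let $b_k^{\rm hr}(M)$ be the dimension of the space $H^k_{\rm hr}$ of classes with a symplectically harmonic representative.

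### Known results

Fernández, Muñoz and Ugarte [FMU] studied these invariants under blow-ups and passage to Donaldson submanifolds. They obtained simply connected $2n$-manifolds that are $s$-Lefschetz but not $(s+1)$-Lefschetz, for every even $s\ge2$ and $n\ge s+2$. They also gave examples with $s=3$. Examples with $s=1$ are due to Gompf [Go1]. Cavalcanti [Ca] studied how the $\kappa_k$ change under more general blow-ups. The full Lefschetz structure has been computed for special families, recently for certain nilmanifolds [Zh]. I know of no earlier determination of the structures that can occur.

The strongest general realization results I know are the following.

* Every finitely presented group is the fundamental group of a closed symplectic manifold (Gompf [Go1]).
* Every closed oriented even-dimensional manifold receives a map of positive degree from a closed symplectic manifold (Fine–Panov [FP]). Neither the symplectic class nor the connectivity of the map is prescribed.
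* Symplectic cobordisms with an overtwisted concave end satisfy an existence $h$-principle (Eliashberg–Murphy [EM]). On closed manifolds this gives forms with a conical singularity.

### New results

A map is *$n$-connected* if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

**Theorem A.** *Let $X$ be a connected finite CW complex and let $n\ge1$. Suppose that $a\in H^2(X;\mathbb Q)$ and $z\in H_{2n}(X;\mathbb Q)$ satisfy $\langle a^n,z\rangle>0$. Then there are a closed connected symplectic manifold $(M^{2n},\omega)$ and an $n$-connected map $f:M\to X$ such that $[\omega]=f^*a$ and $f_*[M]$ is a positive multiple of $z$.*

The hypothesis $\langle a^n,z\rangle>0$ is clearly necessary.

Under multiplication by $[\omega]$, the graded space $H^*(M;\mathbb R)$ is a direct sum of *strings*. A string of type $[b,c]$, where $c=b+2r$, has a basis $x,[\omega]x,\dots,[\omega]^rx$ with $\deg x=b$ and $[\omega]^{r+1}x=0$. The multiset of types is an invariant of $(M,\omega)$.

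Call a type *low*, *centred* or *high* according as $b+c$ is less than, equal to or greater than $2n$. Poincaré duality matches $[b,c]$ with $[2n-c,2n-b]$. Hard Lefschetz holds exactly when all strings are centred, so the low strings record its failure completely.

**Theorem B.** *Let $n\ge2$. A finite multiset of low types $[b,c]$ is the multiset of low strings of a closed connected symplectic $2n$-manifold if and only if all $b\ge1$. It is realized by a simply connected one if and only if all $b\ge2$.*

**Corollary C.** *Let $n\ge2$.*

1. *Every sequence $(\kappa_1,\dots,\kappa_{n-1})$ of nonnegative integers occurs for a closed symplectic $2n$-manifold, which can be taken simply connected if $\kappa_1=0$. In particular, for **every** $s\ge1$ and $n\ge s+2$ there is a simply connected example that is $s$-Lefschetz but not $(s+1)$-Lefschetz.*
2. *Let $(d_j)_{j\ge0}$ be nonnegative integers with $d_j=0$ for $j\ge2n$. There is a closed symplectic $2n$-manifold with $b_j-b_j^{\rm hr}=d_j$ for all $j$ if and only if*
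$$d_k\le d_j\quad\text{whenever}\quad k\le n,\quad k\le j\le 2n-k+2,\quad j\equiv k \pmod 2 .$$
*It can be taken simply connected if and only if, in addition, $d_{2n-1}=0$.*

Section 7 has further applications to cohomology rings, Betti numbers, domination and fundamental groups. We do not control $b_n(M)$ or the multiple of $z$. In particular, we do not decide whether a given manifold is symplectic.

The proof of Theorem A is by induction on $n$. Surgery and [EM] turn a solution in dimension $2n-2$ into a solution in dimension $2n$ that has an overtwisted sphere as concave boundary. Such a sphere cannot be filled. The main new step, Proposition 5.2, removes it after passing to a double branched cover.

## 2. Conventions and quoted results

A boundary is *concave* if $\omega=d\lambda$ near it and the Liouville field of $\lambda$ points inward. A *prequantization* is a Hermitian line bundle $\mathcal L$ with a unitary connection of curvature $-2\pi i\omega$.

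Fix a compatible almost complex structure $J$. A section $s$ of $\mathcal L^k$ is *$K$-bounded* if
$$|\nabla^js|\le Kk^{j/2},\qquad |\nabla^j\bar\partial s|\le Kk^{j/2}\qquad(0\le j\le2).$$

**(T1)** (Mohsen [Mo, §2.2], extending [Do].) Let $H$ be a closed real hypersurface in a prequantized almost Kähler manifold, which need not be compact. Put $\xi=TH\cap JTH$. Given $K,\varepsilon>0$, there is $\eta>0$ with the following property. For all large $k$, every $K$-bounded section of $\mathcal L^k$ can be changed by an $\varepsilon$-bounded section so that the result $s$ satisfies
$$\max\big(|s|,\;k^{-1/2}\,\big|(\nabla s)|_\xi\big|\big)\ge\eta\quad\text{on }H.$$

**(T2)** ([EM, Theorem 1.1].) Let $W$ be a connected almost symplectic cobordism of dimension at least $4$ between two nonempty overtwisted contact manifolds. Then its almost symplectic structure is homotopic, relative to the boundary up to a conformal factor, to a Liouville cobordism structure between these contact manifolds.

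**(T3)** Contact $(+1)$-surgery on a Legendrian sphere lying in a page of an open book composes the monodromy with an inverse Dehn twist [Av, vK]. The open book with page $T^*S^{n-1}$ and monodromy one inverse Dehn twist is overtwisted. This is classical for $n=2$. For $n\ge3$ it is a case of [CMP, Theorem 1.1], since this open book is a negative stabilization.

**(T4)** (Gromov; see [EMi, Chapter 16].) Consider a Legendrian immersion into a contact $(2n+1)$-manifold, defined near $\partial D^n$. It extends over $D^n$ if its differential extends to a Lagrangian monomorphism from $TD^n$ to the contact distribution.

**(T5)** Let $E$ be a virtual complex vector bundle over a connected finite complex $X$. An *$E$-structure* on a manifold $N$ is a map $f:N\to X$ together with a stable real isomorphism $TN\cong f^*E$. It orients $N$. By Pontryagin–Thom and Serre's finiteness theorem, the bordism group of closed $j$-manifolds with $E$-structure is rationally isomorphic to $H_j(X;\mathbb Q)$, via $f_*[N]$. If $N^{2n}$ is compact, then interior surgeries compatible with the $E$-structure make $f$ $n$-connected [Wa, Theorem 1.2].

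We also use the basic theory of Weinstein handles [CE].

## 3. Hypersurfaces and cyclic covers

We need a version of Donaldson's theorem for concave boundaries. Related results treat convex boundaries [Pr] and complements of isotropic submanifolds [AGM].

**Proposition 3.1.** *Let $(N^{2n},\omega)$ be compact, with concave or empty boundary, and with prequantization $\mathcal L$. Suppose that near $\partial N$ there is a unit section $e$ with $\nabla e=-2\pi i\lambda e$, where $\lambda$ is the Liouville form of the boundary. For all large $k$ there is a section $u$ of $\mathcal L^k$, transverse to zero, such that:*

1. *$u=e^k$ near $\partial N$;*
2. *$D=u^{-1}(0)$ is symplectic, and $u$ induces its symplectic coorientation;*
3. *$N$ is obtained from a tubular neighbourhood of $D$ by attaching handles of index at least $n$.*

*Proof.* Write a collar as $[\rho_0,\rho_1]\times\partial N$, with $\rho_0<1<\rho_1$, boundary $\{\rho=\rho_0\}$, and $\lambda=\rho\alpha$ for a contact form $\alpha$. Extend $N$ to $N^+$ by allowing all $\rho>0$. Choose $J$ so that on the collar it preserves $\xi=\ker\alpha$ and sends $\partial_\rho$ to the Reeb field. Then $\theta=2\pi\rho(d\rho+i\alpha)$ has type $(1,0)$ and vanishes on $\xi$. Put
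$$\sigma=\exp\big(-\pi k(\rho^2-1)\big)\,e^k,\qquad\text{so that}\qquad\nabla\sigma=-k\theta\sigma,\quad\bar\partial\sigma=0 .$$
Cut $\sigma$ off near $\rho=\rho_1$ with a fixed cutoff, and extend it by zero. The error and its derivatives are exponentially small in $k$. If $\partial N$ is empty, put $\sigma=0$ and ignore the collar below.

*Choice of a bounded section.* There are $K,\eta>0$ and, for all large $k$, a $K$-bounded section $s$ with
$$\max(|s|,k^{-1/2}|\nabla s|)\ge\eta\ \text{ on }N,\qquad \max\big(|s|,k^{-1/2}\big|(\nabla s)|_\xi\big|\big)\ge\eta\ \text{ on }\{\rho=1\}.\tag{1}$$
For the first inequality we use a product trick from [Mo]. Choose a closed hypersurface in $N^+\times\mathbb C$ containing $N\times S^1$. Its complex tangency along $N\times S^1$ is $TN$. Apply (T1) to it, starting from the zero section, and restrict to $N^+\times\{1\}$. Then apply (T1) to $\{\rho=1\}$, with $\varepsilon$ small enough that the first inequality survives with a smaller constant.

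By the derivative bounds, the second inequality in (1) holds with $\eta/2$ on a band $|\rho-1|\le ck^{-1/2}$, where $c>0$ is independent of $k$.

*Transversality.* Put $u=s+\sigma$. Then
$$|\bar\partial u|=O(1),\qquad|\nabla\bar\partial u|=O(k^{1/2}).\tag{2}$$
We claim that for some $\eta'>0$ and all large $k$,
$$|u|\le\eta'\ \Longrightarrow\ |\nabla u|\ge\eta'k^{1/2}.\tag{3}$$
There are three regions.

* Where $\rho\le1-ck^{-1/2}$, we have $|\sigma|\ge\exp(\pi c\sqrt k)$. So $|u|>1$.
* On the other side of the band, including the complement of the collar, $\sigma$ and $\nabla\sigma$ tend uniformly to zero. So (3) follows from (1).
* In the band, suppose that $|u|\le\eta/4$. If $|s|<\eta/2$, then $(\nabla u)|_\xi=(\nabla s)|_\xi$ has norm at least $\eta\sqrt k/2$. Otherwise $|\sigma|\ge\eta/4$, and $|\nabla u|\ge k|\theta|\eta/4-K\sqrt k\ge\sqrt k$.

This proves (3). By (2) and (3), $|\bar\partial u|<|\partial u|$ along $D$. This gives transversality and assertion 2.

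*Handles.* We follow Donaldson's Morse argument. On $N\setminus D$ put $\varphi=\log|u|^2$ and $\gamma=\nabla u/u$. Then $d\varphi=2\operatorname{Re}\gamma$ and $d\gamma=-2\pi ik\omega$, so
$$d(d\varphi\circ J)=4\pi k\omega+4\operatorname{Im}d(\bar\partial u/u).$$
At a critical point $|\partial u|=|\bar\partial u|=O(1)$. Hence $|u|>\eta'$ there, by (3), and the last term is $O(\sqrt k)$, by (2). For $v\ne0$ it follows that
$$\operatorname{Hess}\varphi(v,v)+\operatorname{Hess}\varphi(Jv,Jv)=-d(d\varphi\circ J)(v,Jv)<0.$$
A subspace on which the Hessian is nonnegative therefore contains no complex line. So the Hessian has at least $n$ negative eigenvalues. This persists under a small Morse perturbation.

Near $\partial N$ the function $s/\sigma$ is exponentially small in $C^1$, so $\varphi$ increases strictly towards the boundary. This proves assertion 3. Finally, $u/e^k$ has positive real part near $\partial N$. We can therefore change $u$ to $e^k$ there without changing $D$. ∎

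The symplectic form in the next lemma is the usual one on a branched cover; compare [Go2].

**Lemma 3.2.** *Let $(N^{2n},\omega)$ be compact and connected, let $\mathcal K$ be a complex line bundle, and let $m\ge2$. Let $u$ be a transverse section of $\mathcal K^m$ whose zero set $D\subset\operatorname{Int}N$ satisfies assertions 2 and 3 above. Let $O$ be a neighbourhood of $D$, and consider*
$$\pi:N'=\{w\in\mathcal K:w^m=u\}\to N.$$
*Then $\pi$ is $n$-connected, and $N'$ has a symplectic form in the class $\pi^*[\omega]$ that equals $\pi^*\omega$ outside $\pi^{-1}O$. The real isomorphism*
$$TN'\oplus\pi^*\mathcal K^m\cong\pi^*(TN\oplus\mathcal K)\tag{4}$$
*given by the defining equation is homotopic to a complex one. Outside $\pi^{-1}O$, the latter is the sum of $d\pi$ and an isomorphism of line bundles.*

*Proof.* Choose a metric and a unitary connection on $\mathcal K$ such that $u$ is parallel of norm one outside $O$. On the total space of $\mathcal K$ put
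$$\beta=\tfrac12\operatorname{Im}(\bar w\nabla w),\qquad \Omega=\pi^*\omega+\varepsilon\,d\beta.$$
The horizontal and vertical spaces are $\Omega$-orthogonal. For small $\varepsilon>0$, the form $\Omega$ is thus symplectic on a disc bundle containing $N'$, with complex tangent bundle $\pi^*(TN\oplus\mathcal K)$.

On $N'$ we have
$$\Omega^n=\pi^*\omega^n+n\varepsilon\,\pi^*\omega^{n-1}\wedge d\beta+O(\varepsilon^2).$$
The first term is nonnegative, and it is positive off $\pi^{-1}D$. Along $\pi^{-1}D$ we have $TN'=TD\oplus\mathcal K$, so the second term is positive nearby. Hence $N'$ is a symplectic submanifold for small $\varepsilon$.

The derivative of $w^m-u$ identifies the symplectic normal bundle of $N'$ with $\pi^*\mathcal K^m$, preserving orientation. This gives the complex form of (4). Outside $\pi^{-1}O$ the submanifold $N'$ is horizontal, which gives the assertions about that region.

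Let $T$ be the tubular neighbourhood of $D$. Order the handles by index, and let $N_n$ be the union of $T$ and the $n$-handles. Every handle lifts to $m$ handles, and $\pi^{-1}T\to T$ is a homotopy equivalence. Let $N_n'$ be the union of $\pi^{-1}T$ and one lift of each $n$-handle. Then $N_n'\to N_n$ is a homotopy equivalence, so $N'_n\to N$ is $n$-connected. Also $N_n'\to N'$ is onto on $\pi_i$ for $i<n$. It follows that $\pi$ is $n$-connected. ∎

## 4. An overtwisted sphere

In Sections 4 and 5 we assume $n\ge2$. Weinstein cobordisms from overtwisted manifolds to the standard sphere appear in [CMP]. We need an explicit one.

Let $B\subset\mathbb C^n$ be the unit ball. To the concave side of a collar of $\partial B$, attach two disjoint Weinstein $n$-handles whose cocores are copies of $B\cap\mathbb R^n$ and $B\cap i\mathbb R^n$. This gives a Weinstein cobordism $C_1$ from a contact manifold $Y_1$ to $\partial B$. It has three properties.

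* $C_1$ immerses symplectically in $B$, as a neighbourhood of $\partial B$ and the two discs. So the standard complex trivialization along $\partial B$ extends over $TC_1$.
* $Y_1$ is overtwisted. Indeed, the open book $\arg\sum z_j^2$ on $\partial B$ has page $T^*S^{n-1}$ and monodromy one Dehn twist. The two Legendrian spheres are the zero sections of two pages, and $Y_1$ is obtained by $(+1)$-surgery on both. Now apply (T3).
* $C_1\cong(S^{2n-1}\times[0,1])\,\#\,(S^n\times S^n)$. To see this, glue a second copy of $B$ to the convex end. The two discs double to spheres with trivial normal bundles that meet once transversely, and the glued manifold is their plumbing.

The Legendrian link lies in $\partial B\setminus\{\mathrm{pt}\}$, so it can be placed in any Darboux ball. Let $P$ be a closed connected contact $(2n-1)$-manifold. Using $p\ge1$ disjoint Darboux balls, we obtain a Weinstein cobordism
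$$C_p(P)\cong(P\times[0,1])\,\#\,p(S^n\times S^n)$$
from the overtwisted manifold $P\,\#\,pY_1$ to $P$. Its complex tangent bundle is pulled back from its restriction to $P$, by a retraction that sends the handles into the Darboux balls.

Write $C_p=C_p(\partial B)$, and let $Y_p$ be its concave end. Thus $Y_p$ is an overtwisted sphere. The cobordism $C_p$ is obtained by attaching Weinstein handles along a link $\Lambda\subset Y_p$ of $2p$ parametrized Legendrian spheres. Fix a complex trivialization $\tau$ of $TC_p$ that is standard along $\partial B$.

The classes of the two boundary spheres in $\pi_{2n-1}(C_p)$ differ by a sum of Whitehead products. These vanish in a topological group. Hence:

**(W)** *A map from $C_p$ to a topological group is null-homotopic on one boundary sphere if and only if it is null-homotopic on the other.*

### The obstruction to an almost complex structure

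Let $W^{2n}$ be compact and connected, with a stable complex structure that is induced along $\partial W$ by a complex structure on $TW|_{\partial W}$. Since $U/U(n)$ is $2n$-connected, the stable structure is represented by a complex bundle $\mathcal V$ of rank $n$ extending $TW|_{\partial W}$. Define
$$\delta(W)=e(\mathcal V)-e(TW),$$
where both Euler numbers are taken relative to the same nowhere zero section on $\partial W$.

There is a single obstruction to destabilizing the real isomorphism $\mathcal V\cong TW$ relative to $\partial W$. It lies in
$$H^{2n}\big(W,\partial W;\pi_{2n}(O/O(2n))\big)=\mathbb Z.$$
The generator corresponds to $TS^{2n}$, so $\delta(W)$ is twice this obstruction, up to sign. Thus $\delta(W)$ is even. If it vanishes, the boundary structure extends to an almost complex structure inducing the given stable structure.

The number $\delta$ is additive under gluing. It equals $-\chi$ on closed stably framed manifolds. In particular, connected sum with a stably framed $S^n\times S^n$ changes it by $-2(-1)^n$.

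**Lemma 4.1.** *The framing $\tau|_{Y_p}$ extends to a stable real framing of a smooth ball $B_p$ capping the concave end of $C_p$, and $\delta(B_p)=-2p(-1)^n$.*

*Proof.* Write the stably framed double of $B$ as $S^{2n}=B\cup\bar B$. Then $\delta(\bar B)=-2$. The manifold
$$B_p\cup C_p\cup\bar B=\#_p(S^n\times S^n)$$
is stably parallelizable. Compare $\tau$ with one of its stable framings. The difference is null-homotopic on $\partial B$, because $\tau$ extends stably over $\bar B$. By (W) it is null-homotopic on $Y_p$. So $\tau$ extends over $B_p$. Since $\delta(C_p)=0$, additivity gives $\delta(B_p)-2=-(2+2p(-1)^n)$. ∎

## 5. Removing the overtwisted boundary

We first record a standard neighbourhood construction.

**Lemma 5.1.** *Let $U_0$ be a compact domain in a symplectic $2n$-manifold. Let $\lambda_0$ be a primitive of $\omega$ near $U_0$ whose Liouville field points outward along the frontier of $U_0$. Let $G$ be a compact embedded Lagrangian that meets $U_0$ exactly in $\partial G$ and is tangent to the Liouville field near $\partial G$.*

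*Then $U_0\cup G$ has arbitrarily small regular neighbourhoods $U$ on which $\lambda_0|_{U_0}$ extends to a primitive $\lambda'$, with $\lambda'|_{TG}=0$ and with Liouville field pointing outward along the frontier. The domain $U$ is obtained from $U_0$ by attaching handles of index at most $n$. If $G$ is a union of discs, this is Weinstein handle attachment along $\partial G$.*

*Proof.* Near the Legendrian $\partial G$, use the Liouville flow and the Legendrian neighbourhood theorem to write $\lambda_0=\exp(t)(dz+y\,dq)$, with $G=\{z=y=0,\ t\ge0\}$. Put $p_t=-\exp(t)z$ and $p_q=\exp(t)y$. These are cotangent coordinates in which $\lambda_0=\lambda_{\rm can}-dp_t$. Extend them to a Weinstein neighbourhood of $G$.

Let $\chi(t)$ be a nonincreasing cutoff equal to $1$ near $t=0$, and set $\lambda'=\lambda_{\rm can}-d(\chi p_t)$. Its Liouville field is
$$p\,\partial_p+\chi\,\partial_t-\chi'p_t\,\partial_{p_t}.$$
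For a metric on $G$ that is a product on the collar, this field strictly increases $|p|$ off the zero section. Take $U=U_0\cup\{|p|\le\varepsilon\}$ and round the corner. A handle decomposition of $G$ relative to $\partial G$ gives the handles. For discs this is the Weinstein handle, up to a homotopy of Liouville forms. ∎

Now let $\mathcal L$ be a Hermitian line bundle on $X$, and put $a=c_1(\mathcal L)$.

**Proposition 5.2.** *Let $(N^{2n},\omega)$ be compact and connected, with concave boundary $Y=Y_p$. Let $f:N\to X$ be $n$-connected and constant near $Y$, with $[\omega]=f^*a$. Suppose that, for some virtual complex bundle $E$ on $X$, there is a stable complex isomorphism $TN\cong f^*E$ that restricts to $\tau$ along $Y$.*

*Then there are a closed connected symplectic manifold $(M,\omega_M)$ and an $n$-connected map $f_M:M\to X$ with*
$$[\omega_M]=f_M^*a,\qquad (f_M)_*[M]=2f_*[N,Y].$$
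*Moreover, $TM$ is stably complex isomorphic to the pullback of a virtual complex bundle on $X$.*

*Proof.* Give $f^*\mathcal L$ a connection of curvature $-2\pi i\omega$, and denote it again by $\mathcal L$. Fix a collar of $Y$ on which $f$ is constant and $\omega=d\lambda$, with $\lambda=\rho\alpha$. The collar is simply connected, so it carries a unit section $e$ with $\nabla e=-2\pi i\lambda e$.

**Step 1: immersed discs.** Let $\Lambda^0=\Lambda$, and let $\Lambda^1$ be a small Reeb push-off of it.

Each component of $\Lambda$ bounds a core disc in $C_p$. A frame of that disc gives a complex frame of $TC_p$ along its boundary. Its comparison with $\tau$ is a null-homotopic map $S^{n-1}\to GL_n(\mathbb C)$. The trivialization $\tau|_Y$ extends over the collar in $N$, and each component of $\Lambda$ is null-homotopic in the sphere $Y$. So the cylinders over $\Lambda^0$ extend to formal Lagrangian discs in the collar. The same holds for $\Lambda^1$.

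Apply (T4) in the product of the open collar with $\mathbb R$, with contact form $dz-\lambda$, and project to the collar. We obtain a Lagrangian immersion
$$\iota:\Delta=\Delta^0\sqcup\Delta^1\to N,$$
where $\Delta^j$ is a union of $2p$ discs. Near $Y$, the image of $\Delta^j$ is the cylinder over $\Lambda^j$. After a generic perturbation, the only multiple points are finitely many transverse interior double points. Write $\iota^*\lambda=dh$, with $h=0$ near $\partial\Delta$.

**Step 2: adjusting the actions.** At a double point $\iota(x)=\iota(y)$, replace the sheet through $x$ by the graph of $d(\varepsilon\psi)$. Here $\psi$ is a bump function with small support that equals $1$ near $x$. This changes $h(x)-h(y)$ by $\varepsilon$. There is $\varepsilon_0>0$ such that these changes, made independently with $|\varepsilon|\le\varepsilon_0$, do not alter the set of double points.

Fix an integer $\ell>1/\varepsilon_0$. We can then arrange that at every double point
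$$\ell\,(h(x)-h(y))\in\begin{cases}\frac12+\mathbb Z&\text{if $x,y$ lie in the same }\Delta^j,\\[2pt] \mathbb Z&\text{otherwise.}\end{cases}\tag{5}$$

**Step 3: a branch locus that avoids the discs.** Around each double point choose a small Darboux ball in which the two sheets are $\mathbb R^n$ and $i\mathbb R^n$. Give it the radial Liouville form. Let $U_0$ be the union of these balls and a thin collar of $Y$ carrying $\lambda$.

Apply Lemma 5.1 to the part of $\iota(\Delta)$ outside $U_0$. We obtain a regular neighbourhood $U$ of $Y\cup\iota(\Delta)$, contained in the fixed collar, and a primitive $\lambda'$ on $U$. It satisfies $\iota^*\lambda'=0$ and equals $\lambda$ near $Y$. The closure $N_1$ of $N\setminus U$ has concave boundary with respect to $\lambda'$.

The closed form $\lambda-\lambda'$ vanishes near $Y$ and pulls back to $dh$. Its periods are therefore generated by the numbers $h(x)-h(y)$, which lie in $\frac1{2\ell}\mathbb Z$. So $\lambda-\lambda'=dH$ for a map $H:U\to\mathbb R/\frac1{2\ell}\mathbb Z$ with $H=0$ near $Y$ and $H\circ\iota\equiv h$. The unit section
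$$e'=\exp(4\pi i\ell H)\,e^{2\ell}$$
of $\mathcal L^{2\ell}|_U$ satisfies $\nabla e'=-2\pi i(2\ell\lambda')e'$.

Apply Proposition 3.1 to $(N_1,2\ell\omega,\mathcal L^{2\ell},e')$ with $k$ large and **odd**. Extend the resulting section $u$ of $\mathcal L^{2\ell k}$ over $U$ by $(e')^k$.

The domain $U$ is built from a collar of $Y$ by handles of index at most $n$. Dually, $N$ is built from $N_1$ by handles of index at least $n$. So Lemma 3.2 applies to $N$, with $\mathcal K=\mathcal L^{\ell k}$, $m=2$ and $O$ disjoint from $U$. We obtain an $n$-connected double branched cover $\pi:N'\to N$ whose symplectic form is $\pi^*\omega$ over $U$. Its boundary consists of two copies of $Y$, namely
$$Y^j=\{w=(-1)^je^{\ell k}\},\qquad j=0,1.$$

**Step 4: embedded lifts.** Lift $\iota$ to $N'$ by
$$w(x)=(-1)^j\exp\big(2\pi i\ell k\,h(x)\big)\,e^{\ell k},\qquad x\in\Delta^j.$$
Then $w(x)^2=u(\iota(x))$, as required. By (5), and because $k$ is odd, $w(x)=-w(y)$ at **every** double point. The lift is therefore a Lagrangian embedding of all of $\Delta$. The boundary of the lift of $\Delta^j$ is the link $\Lambda^j\subset Y^j$.

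**Step 5: closing up.** Both links are Legendrian isotopic to $\Lambda$. By Lemma 5.1, the union of $Y^j$ and the lift of $\Delta^j$ has a neighbourhood in $\pi^{-1}U$ that is a copy of $C_p$, up to Liouville homotopy. The two neighbourhoods can be taken disjoint.

Remove them. What remains is a symplectic manifold $M_0$ whose concave boundary consists of two standard contact spheres. Every positive contact form for the standard sphere is induced by a star-shaped domain in $\mathbb C^n$. Gluing in two such domains gives a closed symplectic manifold $M$.

The map $f\pi$ is constant on the removed pieces. Extend $f\pi|_{M_0}$ by that constant to define $f_M$. Then $(f_M)_*[M]=2f_*[N,Y]$. The equality $[\omega_M]=f_M^*a$ holds on $M_0$, and hence on $M$.

Up to homotopy, $N'$ is the wedge of $M_0$ with $n$-spheres on which $f\pi$ is constant. Since $f\pi$ is $n$-connected, so is its restriction to $M_0$, and hence so is $f_M$.

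Finally, (4) gives a stable complex isomorphism
$$TN'\cong(f\pi)^*(E+\mathcal L^{\ell k}-\mathcal L^{2\ell k}).$$
On each removed copy of $C_p$ this is a stable trivialization. It is homotopic to $\tau$ along $Y^j$, because every map $Y\to\mathbb C^*$ is null-homotopic. By (W), it is homotopic to the standard trivialization on the other boundary sphere. It therefore extends over the star-shaped domains. ∎

## 6. Proof of Theorem A

After rescaling, we may assume that $a=c_1(\mathcal L)$ for a Hermitian line bundle $\mathcal L$ on $X$. Let $S\to X$ be its unit circle bundle. We prove the theorem by induction on $n$, together with the following assertion.

$(*)$ *$TM$ is stably complex isomorphic to $f^*E$ for some virtual complex bundle $E$ on $X$.*

**The case $n=1$.** Represent a positive multiple of $z$ by a map $f$ from a closed connected oriented surface $M$. Add handles, without changing the homology class, to make $f$ onto on $\pi_1$. Put $A=\langle a,f_*[M]\rangle>0$. Add trivial handles until $A$ divides $\chi(M)$. Then $TM$ is a power of $f^*\mathcal L$. Take an area form of total area $A$.

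Now let $n\ge2$. The inductive hypothesis, applied to $a\cap z$, gives a symplectic manifold $(\Sigma^{2n-2},\omega_\Sigma)$ with an $(n-1)$-connected map to $X$. It also gives an $E$-structure on $\Sigma$ that is complex for $\omega_\Sigma$. We omit pullbacks from the notation for bundles.

**Step 1: a smooth manifold containing several copies of $\Sigma$.** By (T5), some closed $2n$-manifold $\widehat N$ with an $(E+\mathcal L)$-structure represents a positive multiple of $z$. The zero set of a transverse section of $\mathcal L$ on $\widehat N$ has an $E$-structure, and it represents a positive multiple of $a\cap z$. By (T5) again, after replacing $\widehat N$ by several copies of itself, this zero set is $E$-bordant to $m$ disjoint copies of $\Sigma$, for some $m\ge2$.

Attach the disc bundle of $\mathcal L$ over this bordism to $\widehat N\times[0,1]$, along a tubular neighbourhood of the zero set in $\widehat N\times\{1\}$. Replace $\widehat N$ by the new end.

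Now $\widehat N$ contains $m$ copies of a disc bundle $V^+$ of $\mathcal L|_\Sigma$, with the structure induced from $\Sigma$. Off their zero sections, $\mathcal L$ has a unit section $e$. On the disc bundles it is the tautological section $v\mapsto v/|v|$.

**Step 2: making the zero set highly connected.** For large $k$, apply Proposition 3.1 on $\Sigma$ to obtain a section $u$ of $\mathcal L^{mk}$. Let $\Sigma'\to\Sigma$ be the $m$-fold cover of Lemma 3.2, with $\mathcal K=\mathcal L^k$. Its symplectic class is the pullback of $a$, and its map to $X$ is $(n-1)$-connected. By (4), it has a complex $E'$-structure, where
$$E'=E+\mathcal L^k-\mathcal L^{mk}.$$

Choose a transverse section $u^+$ of $\mathcal L^{mk}$ on $V^+$ that equals the pullback of $u$ near the zero section and equals $e^{mk}$ near $\partial V^+$. The manifold $V'=\{w^m=u^+\}$ has an $(E'+\mathcal L)$-structure given by its defining equation. It contains a disc bundle of $\mathcal L$ over $\Sigma'$, and its boundary is $m$ copies of $\partial V^+$.

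Wherever $e$ is defined, it identifies $E'$ with $E$. Under this identification the structure on each boundary component of $V'$ is homotopic to the original one, since the derivative of $w^m$ there is a nonzero constant.

We may therefore replace the $m$ copies of $V^+$ in $\widehat N$ by $V'$. This does not change the class in $H_{2n}(X;\mathbb Q)$, because the difference cycle maps to $X$ through the $(2n-2)$-manifold $\Sigma$.

Rename $\Sigma'$ and $E'$ as $\Sigma$ and $E$. We now have
$$\widehat N=V\cup_PW,$$
where $V$ is a disc bundle of $\mathcal L$ over $\Sigma$ and $P=\partial V$. The section $e$ lifts the map $W\to X$ to $S$.

**Step 3: the symplectic pieces, and surgery.** Give $\mathcal L|_\Sigma$ a connection of curvature $-2\pi i\omega_\Sigma$. On $V\setminus\Sigma$ define $\alpha$ by $\nabla e=-2\pi i\alpha e$. Normalize the fibre radius $r$ so that $V=\{r\le1/2\}$, and put $\lambda=(1-r^2)\alpha$.

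The form $d\lambda$ extends to a symplectic form on $V$, with complex tangent bundle $T\Sigma\oplus\mathcal L$ and concave boundary $P$. The connection $\nabla+2\pi ir^2\alpha$ is smooth on $V$ and is a prequantization. In it, $e$ has connection form $-2\pi i\lambda$.

Let $C_+=C_1(P)$ be the cobordism of Section 4, from an overtwisted manifold $P'$ to $P$. The retraction $C_+\to P$ extends both the lift to $S$ and the complex $(E+\mathcal L)$-structure over $C_+$. Insert the double of $C_+$ along $P'$ between $V$ and $W$. This does not change the homology class, since the inserted piece maps through $P$. We can now write
$$W=C_+\cup_{P'}W_1.$$

By (T5), applied over $S$, interior surgeries make $W_1\to S$ $n$-connected. They change $\widehat N$ by a bordism over $X$.

Take the connected sum of $W_1$ with $g$ stably framed copies of $S^n\times S^n$, mapped to a point. The map to $S$ remains $n$-connected. Make it constant near an interior ball, and identify that ball with the stably framed ball $B_p$ of Lemma 4.1. Then $W_2=W_1\setminus\operatorname{Int}B_p$ is a connected cobordism from $Y_p$ to $P'$, and
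$$\delta(W_2)=\delta_0+2(-1)^n(p-g).$$
Here the even integer $\delta_0$ is the value of $\delta(W_1)$ before taking connected sums. Choose $p\ge1$ and $g\ge0$ so that $\delta(W_2)=0$.

Now $W_2$ is an almost symplectic cobordism between overtwisted manifolds. By (T2) it has a Liouville structure in the given homotopy class. After rescaling and inserting pieces of symplectizations, this structure glues to $C_+$ and to $V$. Thus
$$N=V\cup C_+\cup W_2=\widehat N\setminus\operatorname{Int}B_p$$
is symplectic, with concave boundary $Y_p$. Its complex tangent bundle is stably isomorphic to $E+\mathcal L$, by an isomorphism equal to $\tau$ on $Y_p$.

The form $\lambda$ now extends over $N\setminus\Sigma$ as a primitive of $\omega$. The formula $\nabla e=-2\pi i\lambda e$ extends the prequantization of $V$ to the bundle $\mathcal L$ on all of $N$. Hence $[\omega]$ is the pullback of $a$.

**Step 4: the map $N\to X$ is $n$-connected.** The manifold $W$ is obtained from $W_1$ by attaching $n$-handles, so $W\to S$ is $n$-connected. The map $P\to S$ is a pullback of $\Sigma\to X$, so it is $(n-1)$-connected. Hence $(W,P)$ is $(n-1)$-connected. Up to homotopy, $W$ is thus obtained from $P$ by attaching cells of dimension at least $n$.

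Let $T\to\widehat N$ be the pullback of the circle bundle $S$. The section $e$ gives a decomposition
$$T=T|_V\cup(W\times S^1).$$
The tautological section $P\to T|_V$ is a homotopy equivalence. Therefore $T|_V\cup(W\times\{1\})\simeq W$. The rest of $T$ consists of the cells of $(W,P)\times(S^1,1)$, which have dimension at least $n+1$. So $W\to T$ is $n$-connected.

The composite $W\to T\to S$ is also $n$-connected, and hence so is $T\to S$. This map has the same homotopy fibre as $\widehat N\to X$. So $\widehat N\to X$ is $n$-connected, and removing a ball does not affect this.

Proposition 5.2 now applies to $N$. It gives the required closed manifold, including $(*)$. This completes the induction. ∎

## 7. Applications

### Cohomology rings

**Proposition 7.1.** *In Theorem A, let $R=\{x\in H^*(X;\mathbb Q):x\cap z=0\}$. Suppose that $R$ vanishes in degrees at most $n$, and put $A=H^*(X;\mathbb Q)/R$. Then $f^*$ embeds $A$ as a subalgebra, and*
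$$H^*(M;\mathbb Q)=A\oplus A^\perp,$$
*where $A^\perp$ is concentrated in degree $n$ and is annihilated by $A^{>0}$.*

*Proof.* The map $f^*$ is an isomorphism in degrees below $n$. If $x\in R$ has degree $j>n$, then $f^*x$ pairs trivially with $H^{2n-j}(M)=f^*H^{2n-j}(X)$, so $f^*x=0$. Conversely, $f^*x=0$ implies $x\cap z=0$. Thus $A$ embeds, and the Poincaré pairing is nondegenerate on it.

The algebra $A$ equals $H^*(M)$ in degrees below $n$. By duality the same holds in degrees above $n$. Its orthogonal complement is therefore an $A$-submodule concentrated in degree $n$. ∎

Every rational Poincaré duality algebra $A$ with $A^0=\mathbb Q$ and $A^1=0$ is the cohomology of a simply connected finite complex [Su]. This gives the following.

**Corollary 7.2.** *Let $A$ be such an algebra of formal dimension $2n\ge4$, and let $a\in A^2$ satisfy $a^n\ne0$. Then $(A,a)$ is the rational cohomology ring and symplectic class of a simply connected closed symplectic manifold, up to an orthogonal summand in degree $n$.*

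The summand cannot always be omitted. For example, no closed almost complex manifold has the rational cohomology ring of $\mathbb{CP}^2\#\mathbb{CP}^2$.

### Proof of Theorem B

The only string starting in degree $0$ has type $[0,2n]$. If $M$ is simply connected, no string starts in degree $1$. This proves necessity.

For sufficiency, the empty multiset is realized by $\mathbb{CP}^n$. Next consider a single low type $[b,c]$ with $b\ge1$. Write $c=b+2r$, so that $r<n$. Put
$$X_{b,c}=\mathbb{CP}^n\cup_{\mathbb{CP}^r}\big(S^b\times S^{2n-c}\times\mathbb{CP}^r\big).$$
Both pieces have dimension $2n$. Let $z$ be the sum of their fundamental classes, and let $a$ restrict to the hyperplane class on both. Let $x,y$ be the classes of the two spheres, normalized by $\langle xya^r,z\rangle=1$. Put $v=xy-a^{n-r}$.

We have $\langle a^n,z\rangle=1$. A basis of $H^*(X_{b,c};\mathbb Q)$ is
$$a^j\ \ (0\le j\le n),\qquad xa^j,\ ya^j,\ va^j\ \ (0\le j\le r),$$
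and $a^{r+1}$ annihilates $x$, $y$ and $v$. For the pairing defined by $z$, the cohomology is the orthogonal sum of three $a$-invariant subspaces.

* The powers of $a$ form a centred string, on which the pairing is nondegenerate.
* The classes $xa^j$ and $ya^j$ form mutually dual strings of types $[b,c]$ and $[2n-c,2n-b]$.
* The classes $va^j$ satisfy $\langle va^i\cdot va^j,z\rangle=-1$ if $i+j=2r-n$. All their other pairings vanish.

So $R$ is spanned by the $va^j$ with $j>2r-n$, and all of these have degree greater than $n$. Modulo $R$, the third subspace is zero if $2r<n$. Otherwise it is a centred string of type $[2n-2r,2r]$.

For a multiset of $t\ge1$ types, take the wedge of the corresponding spaces $X_{b,c}$. Let $a$ and $z$ be the sums of the corresponding classes. Again $R$ vanishes in degrees at most $n$. Modulo $R$, the powers of the $t$ hyperplane classes form one string $[0,2n]$ and $t-1$ strings $[2,2n-2]$. The other strings are those listed above.

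Apply Theorem A and Proposition 7.1. The summand $A^\perp$ contributes only strings of type $[n,n]$. So the low strings of $M$ are exactly the prescribed ones. If all $b\ge2$, then $X$ is simply connected, and hence so is $M$. ∎

### Proof of Corollary C

For part 1, apply Theorem B with $\kappa_k$ copies of $[k,k]$ for each $k$.

For part 2, we use the following formulas from [Ya] and [IRTU], which are recalled in [FMU, §§2–3]. For $k\le n$,
$$H^k_{\rm hr}=\ker\big([\omega]^{n-k+1}|_{H^k}\big)+[\omega]H^{k-2}_{\rm hr},\qquad H^{2n-k}_{\rm hr}=[\omega]^{n-k}H^k_{\rm hr}.$$
By induction on $k$, they show that $H^*_{\rm hr}$ is the sum of the low and centred strings. Thus $b_j-b_j^{\rm hr}$ is the number of high strings that are nonzero in degree $j$.

A high string that is nonzero in degree $k\le n$ ends in degree at least $2n-k+2$. This gives the stated inequalities. If $M$ is simply connected, then $b_{2n-1}=0$, so $d_{2n-1}=0$.

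Conversely, assume the inequalities. They force $d_0=d_1=d_2=0$. For $3\le k\le n$, take $d_k-d_{k-2}\ge0$ copies of the high type $[k,2n-k+2]$. These give the required count in every degree at most $n$.

In a degree $j$ with $n<j<2n$, they give the count $d_k$, where $k$ is the largest integer with $k\equiv j\pmod 2$ and $k\le\min(n,2n-j+2)$. Add $d_j-d_k\ge0$ copies of $[j,j]$.

All the dual low types have $b\ge1$, and they have $b\ge2$ if $d_{2n-1}=0$. Now apply Theorem B. ∎

### Further consequences

**Corollary 7.3.** *Let $n\ge2$.*

1. *Any nonnegative integers $b_1,\dots,b_{n-1}$ with $b_{2i}\ge1$ are the corresponding Betti numbers of a closed connected symplectic $2n$-manifold. It can be taken simply connected if $b_1=0$.*
2. *Let $Q^{2n}$ be a closed connected oriented manifold, and let $a\in H^2(Q;\mathbb Q)$ satisfy $\int_Qa^n>0$. Then there is an $n$-connected map $f:M\to Q$ of positive degree from a closed symplectic manifold with $[\omega]=f^*a$.*
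3. *A finitely presented group $\Gamma$ is the fundamental group of a closed symplectic $2n$-manifold with $\omega|_{\pi_2}=0$ if and only if some $a\in H^2(\Gamma;\mathbb R)$ has $a^n\ne0$.*

*Proof.* For part 1, apply Theorem A to a wedge of $\mathbb{CP}^n$ with spheres. For part 2, take $X=Q$ and $z=[Q]$.

For part 3, a class that vanishes on $\pi_2$ is pulled back from $K(\Gamma,1)$. This proves necessity. Conversely, choose $z\in H_{2n}(\Gamma;\mathbb Q)$ with $\langle a^n,z\rangle>0$. Since $H^2(\Gamma;\mathbb R)$ is finite dimensional, we may perturb $a$ to be rational. Choose a $K(\Gamma,1)$ with finite $2$-skeleton. Let $X$ be a finite subcomplex that contains the $2$-skeleton and carries $z$. Theorem A gives $M$ with $\pi_1(M)=\Gamma$ and with symplectic class pulled back from $K(\Gamma,1)$. ∎

Part 1 gives a negative answer to the question, recorded in [Mi, §4], whether the even and the odd Betti numbers of every closed symplectic manifold are nondecreasing up to the middle dimension. Part 2 adds control of the symplectic class and of connectivity to [FP].

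Part 3 answers [KRT, Question 6.1]. The symplectically aspherical groups are exactly the fundamental groups of closed oriented surfaces of positive genus and the finitely presented groups with a real degree two class of nonzero square.
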